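# NON-RULED TORI OVER FINITE FIELDS AND RATIONAL PRODUCTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A product of two varieties is uniruled only if one of the factors is. We show that ruledness behaves in the opposite way. Over every finite field, and over every number field, there are two algebraic tori whose product is rational, although neither is ruled. In fact, every smooth proper fibration birational to either factor has fibres of general type. Such tori are typical: among the simple tori over a finite field with splitting degree $n$, their proportion tends to one as $n\to\infty$. The proof combines the Cartier operator with a count of cyclotomic ideal classes.

## 0. Introduction and plan of the paper

By the work of Swan, Voskresenskii, Endo and Miyata, the stable birational geometry of tori with a cyclic splitting field is governed by the ideal class groups of cyclotomic fields ([Sw], [EM], [CS], [Vo]). In particular, a product of two irrational tori can be rational. The invariants of this theory do not change when a variety is multiplied by $\mathbf P^1$. They therefore cannot tell whether it is *ruled*, that is, birational over the ground field to some $Y\times\mathbf P^1$.

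Here we consider the following form of the direct factor problem.

*If $X_1\times X_2$ is rational, must one of the factors be ruled? Must one of them, if both have dimension at least two, at least be fibred in rationally connected varieties of smaller positive dimension?*

We know no printed source for this exact formulation, but the neighbouring results suggest a positive answer. Pukhlikov [Pu] proved that a product of Fano varieties whose anticanonical systems have mild singularities acquires no new rationally connected fibrations. In the examples of [BCSS], one factor is a projective space. Gong and Xu [GX], building on [TZ], recently found an irrational complex variety with rational square, but it is ruled.

We answer both questions negatively over every field that has a cyclic extension of sufficiently large prime degree.

In §1 we attach a number $\gamma(M)$ to the character lattice $M$ of a torus. It controls the lattice vectors that fit into the Newton polytope of a rational function defined over the ground field.

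In §2 we show that if $\gamma(M)>8$, then the fibres of every fibration carry many pluricanonical forms (Theorem 2.2). The argument is a version of the Noether–Fano method of [IM] and [Pu]. The forms are those given by the Fine interior of a polytope ([Re], Appendix to §4). The closest earlier result is due to Cheltsov, Dubouloz and Kishimoto [CDK]. They exclude Mori fibrations of toric varieties that are equivariant for a group containing many translations. Here only the Galois group is available, and it fixes the origin.

§3 contains the main results. Theorem 3.2 says that $\gamma$ is large for almost all cyclotomic ideal classes, and Theorem 3.3 gives the rational products.

In §4 we describe what remains open. In particular, we do not settle Voskresenskii's conjecture on the rationality of the torus of the principal class.

## §1. Tori and Newton polytopes

**1.1. Notation.** Let $k$ be a field of any characteristic, $\bar k$ an algebraic closure, and $L\subset\bar k$ a finite Galois extension of $k$ with group $G$. Let $M$ be a $G$-lattice of rank $d\ge1$, and put $N:=\operatorname{Hom}(M,\mathbf Z)$. The monomials of the group ring $L[M]$ are denoted $\chi^m$. The torus with character lattice $M$ is
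$$T:=\operatorname{Spec}L[M]^G .$$

**1.2. Definition.** *Put*
$$\gamma(M):=\min\Big\{\frac1{|G|}\sum_{g\in G}|\langle gm,v\rangle|\ :\ 0\ne m\in M,\ 0\ne v\in N\Big\}.\tag{1.1}$$

**1.2.1. Remark.** If $M_{\mathbf Q}$ has a proper nonzero $G$-stable subspace, then $\gamma(M)=0$: take $m$ in this subspace and $v$ in its annihilator. If $d=1$, then $\gamma(M)=1$.

For the rest of this section we assume $\gamma(M)>1$. Then $M_{\mathbf Q}$ is irreducible, $d\ge2$, and $M_{\mathbf R}$ has no nonzero invariant vectors.

**1.3. The polytope of a rational function.** Let $f\in k(T)$ be non-constant. Write $f=F_1/F_0$ with coprime $F_0,F_1\in L[M]$. These remain coprime over $\bar k$. Let $P\subset M_{\mathbf R}$ be the convex hull of the union of their supports. It is not a point.

The function $f$ is $G$-invariant, and the units of $L[M]$ are the nonzero scalar multiples of monomials. Hence each $g\in G$ multiplies $F_0$ and $F_1$ by the same such unit, and $gP$ is a translate of $P$. Let $u\in M_{\mathbf Q}$ be the average of the vertices of $P$. Then
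$$Q:=P-u$$
is a $G$-stable rational polytope. It has dimension $d$, because $M_{\mathbf Q}$ is irreducible. Averaging an interior point over $G$, we see that the origin is interior to $Q$. Put
$$h(v):=-\min_{x\in Q}\langle x,v\rangle,\qquad h_0:=\min_{0\ne v\in N}h(v).\tag{1.2}$$
Since $h$ is bounded below by a norm, the second minimum is attained and $h_0>0$.

**1.4. Lemma.** *If $0<t<\gamma(M)/(4h_0)$, then $t(P-P)\cap M=\{0\}$.*

**Proof.** Choose $v_0\neq 0$ with $h(v_0)=h_0$. For $x\in Q$, the numbers $\langle gx,v_0\rangle$, $g\in G$, are at least $-h_0$, and their sum is zero. The mean of their absolute values is twice the mean of their negative parts, so it is at most $2h_0$.

If $m=t(x-x')$ with $x,x'\in Q$, the mean of $|\langle gm,v_0\rangle|$ is therefore at most $4th_0<\gamma(M)$. For $m\in M$ this forces $m=0$. ∎

## §2. Pluricanonical forms on the fibres

**2.1. Divisorial valuations.** Put $K:=\bar k(T)$. Choose a basis $e_1,\dots,e_d$ of $M$, and put
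$$z_i:=\chi^{e_i},\qquad \Omega:=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}.$$

By a *divisorial valuation* $w$ of $K$ we mean the order of vanishing along a prime divisor $E$ on a smooth, not necessarily proper, model of $K$ over $\bar k$. We associate with it a vector $v_w\in N$ and an integer $A(w)$:
$$\langle m,v_w\rangle:=w(\chi^m),\qquad A(w):=\operatorname{ord}_E(\Omega)+1 .$$

If $v_w=0$, the birational map from the model to $T_{\bar k}$ is regular at the generic point of $E$. Then $A(w)-1$ is the order of its Jacobian along $E$. If this order is zero, the map is étale there and does not contract $E$. Hence:
$$v_w=0\ \Longrightarrow\ A(w)\ge2,\ \text{ or $w$ is the order along a prime divisor of }T_{\bar k}.\tag{2.1}$$

By a *fibration of $T$* we mean a smooth proper $k$-morphism $W\to Y$ with geometrically connected fibres, where $Y$ is a smooth variety, $0<\dim Y<d$, and $W$ is birational to $T$ over $k$. The base $Y$ need not be proper.

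**2.2. Theorem.** *Assume that $\gamma(M)>8$.*

*a) The generic fibre of any fibration of $T$ is of general type.*

*b) If this fibre is a curve of genus $\mathrm g$, then*
$$2\mathrm g-2\ \ge\ (d+1)\Big(\frac{\gamma(M)}8-1\Big).$$

*c) $T$ is not ruled over $k$.*

The proof rests on an upper bound for the order of vanishing of a Laurent polynomial.

**2.2.1. Technical Lemma.** *Let $0\neq F\in\bar k[M]$, let $P_F$ be its Newton polytope, and let $x$ be a vertex of $P_F$. Suppose that $t>0$ and $t(P_F-x)\cap M=\{0\}$. Then every divisorial valuation $w$ of $K$ satisfies*
$$t\,\big(w(F)-\langle x,v_w\rangle\big)\le A(w).\tag{2.2}$$
*In particular, taking $F=1$, we have $A(w)\ge0$.*

The Galois action plays no part in this Lemma. It is proved in the Appendix.

**2.2.2. Proof of Theorem 2.2.** Let $W\to Y$ be a fibration of $T$. Both $W$ and $Y$ are geometrically integral, because $T$ is. Let $V$ be the generic fibre of $W_{\bar k}\to Y_{\bar k}$. It is a smooth proper variety over $\bar k(Y)$ with function field $K$, and it suffices to prove a) and b) for $V$.

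The canonical sheaf of $W_{\bar k}$ restricts to that of $V$. The prime divisors of $V$ give divisorial valuations of $K$ that are trivial on $\bar k(Y)$. We call these valuations *horizontal*.

Choose a non-constant $f\in k(Y)$ and apply 1.3 to it. Since $\gamma(M)>8$, there is a rational number $t$ with
$$\frac2{h_0}<t<\frac{\gamma(M)}{4h_0}.$$
Put $\rho:=th_0/2>1$. Choose positive integers $a,b$ with $b/a=t/2$ and $bu\in M$. Consider the rational pluricanonical form
$$s:=\chi^{bu}\,F_0^{-b}\,\Omega^{\otimes a}.$$

Let $w$ be horizontal, and write $v=v_w$. Since $w(f)=0$, we have $w(F_0)=w(F_1)$. Take a vertex $x$ of $P$ at which $v$ attains its minimum, so that $\langle x,v\rangle=\langle u,v\rangle-h(v)$. This point is a vertex of the Newton polytope of $F_0$ or of $F_1$. By Lemma 1.4, the Technical Lemma applies to that polynomial. In either case we get
$$w(F_0)\le\langle u,v\rangle-h(v)+A(w)/t .$$
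Consequently,
$$\operatorname{ord}_w(s)=a\big(A(w)-1\big)+b\big(\langle u,v\rangle-w(F_0)\big)\ \ge\ a\Big(\frac{A(w)}2-1\Big)+b\,h(v).\tag{2.3}$$
There are two cases.

(i) *$v=0$.* If $A(w)\ge2$, then $\operatorname{ord}_w(s)\ge0$ by (2.3). Otherwise, by (2.1), $w$ is the order along a prime divisor of $T_{\bar k}$. The polynomials $F_0,F_1$ are coprime and have the same order along this divisor, so this order is zero. Thus $\operatorname{ord}_w(s)=0$.

(ii) *$v\ne0$.* Put $\delta:=1-1/\rho>0$. We have $A(w)\ge0$ and $a=bh_0/\rho\le b\,h(v)/\rho$. Hence (2.3) gives
$$\operatorname{ord}_w(s)\ \ge\ b\,h(v)-a\ \ge\ \delta b\,h(v).\tag{2.4}$$

Now let $m\in M\cap\delta bQ$. Then $w(\chi^m)\ge-\delta b\,h(v)$ in both cases. So $\chi^ms$ has no poles on $V$ and is a section of $\omega_V^{\otimes a}$.

Replace $a,b$ by large multiples with the same ratio. Then $\delta bQ$ contains $0,e_1,\dots,e_d$, so $z_1,\dots,z_d$ are ratios of sections of $\omega_V^{\otimes a}$. These functions generate $K$. Hence the $a$-canonical map of $V$ is birational onto its image, which proves a).

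Suppose next that $V$ is a curve. Let $M'$ be the set of those $m\in M$ that annihilate $v_w$ for all horizontal $w$. For such $m$ the function $\chi^m$ has no zeros or poles on $V$, so
$$M'=\{m\in M:\ \chi^m\in\bar k(Y)\}.$$
This sublattice is $G$-stable, because $W\to Y$ is defined over $k$. Its rank is at most $\dim Y<d$. By irreducibility, $M'=0$.

Thus the vectors $v_w$ span $N_{\mathbf Q}$. They also satisfy $\sum_w\deg(w)\,v_w=0$, since principal divisors have degree zero. Therefore $v_w\ne0$ for at least $d+1$ horizontal valuations. By (i) and (2.4),
$$a(2\mathrm g-2)=\sum_w\deg(w)\operatorname{ord}_w(s)\ \ge\ (d+1)(bh_0-a)=(d+1)\,a\,(\rho-1).$$
Divide by $a$ and let $t$ tend to $\gamma(M)/(4h_0)$. Then $\rho$ tends to $\gamma(M)/8$, and b) follows.

Finally, suppose that $T$ is birational to $Y\times\mathbf P^1$. Then $Y$ is geometrically integral of dimension $d-1>0$, and after shrinking it we may assume that it is smooth. The projection to $Y$ is a fibration of $T$, contrary to a). ∎

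**2.3. Remark.** In characteristic zero, consider any dominant rational map from $T$ to a variety of dimension strictly between $0$ and $d$. Resolution of singularities, Stein factorization and generic smoothness turn it into a fibration in the above sense. So if $\gamma(M)>8$, then $T$ is not birational to a Mori fibre space over a base of positive dimension. In the current terminology, it is birationally solid.

## §3. Cyclotomic ideal classes and rational products

**3.1. The tori $T_I$.** From now on, $G$ is cyclic of order $n$, with a chosen generator. Let $\zeta$ be a primitive $n$-th root of unity in $\mathbf C$. Put $R:=\mathbf Z[\zeta]$ and $d:=\varphi(n)$.

A fractional ideal $I$ of $R$ becomes a $G$-lattice of rank $d$ if the generator acts as multiplication by $\zeta$. We denote the corresponding torus by $T_I$. Both $T_I$ and $\gamma(I)$ depend only on the class of $I$.

If $k$ is finite, this construction gives all simple $k$-tori with minimal splitting field of degree $n$, each exactly once. Indeed, the character lattice of such a torus is a torsion-free $R$-module of rank one.

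Put
$$c(n):=n^{\varphi(n)/(5n)}.$$
We have $1\le c(n)\le n$. Moreover $c(n)\to\infty$, because $n/\varphi(n)=O(\log\log n)$. Call the class of $I$ *wide* if $\gamma(I)>c(n)$.

**3.2. Theorem.** *a) As $n\to\infty$, the number of ideal classes of $R$ that are not wide is at most*
$$\exp\big((\tfrac15+o(1))\,d\log n\big).$$

*b) The proportion of wide classes tends to $1$.*

*c) Over a finite field, consider the simple tori with splitting degree $n$. The proportion of those that are non-ruled, and have only fibrations with generic fibre of general type, tends to $1$ as $n\to\infty$, uniformly in the field.*

**Proof.** Write $c=c(n)$, and let $\mathfrak d$ be the different of $R$. The lattice dual to $I$ is $I^{-1}\mathfrak d^{-1}$, with the pairing $\operatorname{Tr}(mv)$.

Suppose that $I$ is not wide. Then there are nonzero $m\in I$ and $v\in I^{-1}\mathfrak d^{-1}$ whose product $\alpha:=mv\in\mathfrak d^{-1}$ satisfies
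$$\sum_{j=0}^{n-1}|\operatorname{Tr}(\zeta^j\alpha)|\le cn .\tag{3.1}$$
In the factorization
$$\alpha\mathfrak d=(mI^{-1})\cdot(vI\mathfrak d)$$
both factors are integral ideals. Thus the class of $I^{-1}$ contains an integral divisor of $\alpha\mathfrak d$. Condition (3.1) does not involve $I$. It therefore suffices to count the possible $\alpha$, and then the divisors of each ideal $\alpha\mathfrak d$.

(i) *The number of elements $\alpha$.* An element $\alpha\in\mathfrak d^{-1}$ is determined by the $n$ integers $\operatorname{Tr}(\zeta^j\alpha)$. Hence the number of solutions of (3.1) is at most
$$2^n\binom{\lfloor cn\rfloor+n}{n}\le\big(2e(c+1)\big)^n\le(4ec)^n .$$
The logarithm of the right-hand side is $n\log(4e)+\frac15d\log n$. Since $n=o(d\log n)$, this equals $(\frac15+o(1))\,d\log n$.

(ii) *The norm of $\alpha\mathfrak d$.* For each complex embedding $\sigma$ of $\mathbf Q(\zeta)$, Fourier inversion on $\mathbf Z/n$ gives
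$$\sigma(\alpha)=\frac1n\sum_{j=0}^{n-1}\operatorname{Tr}(\zeta^j\alpha)\,\sigma(\zeta)^{-j}.$$
So $|\sigma(\alpha)|\le c$. The ideal $\mathfrak d=(\Phi_n'(\zeta))$ divides $n$. Hence
$$\operatorname{Nm}(\alpha\mathfrak d)\le(cn)^d\le n^{2d}.\tag{3.2}$$

(iii) *The number of divisors.* Write $\alpha\mathfrak d=\prod\mathfrak p^{\,r_{\mathfrak p}}$. This ideal has $\prod(r_{\mathfrak p}+1)$ integral divisors. Fix an integer $\kappa\ge1$.

If $\operatorname{Nm}\mathfrak p\ge2^\kappa$, then $r+1\le2^r\le(\operatorname{Nm}\mathfrak p)^{r/\kappa}$ for every integer $r\ge0$. There are at most $2^\kappa d$ other prime ideals, and for them we use
$$r+1\le2\kappa\cdot2^{r/\kappa}\le2\kappa\,(\operatorname{Nm}\mathfrak p)^{r/\kappa}.$$
By (3.2), the logarithm of the number of divisors is at most
$$2^\kappa d\log(2\kappa)+\frac2\kappa\,d\log n .$$
Since $\kappa$ is arbitrary, this logarithm is $o(d\log n)$, uniformly in $\alpha$. Together with (i), this proves a).

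The class number of $R$ is a multiple of the relative class number $h_n^-$. By [Wa], Theorem 4.20,
$$\log h_n^-\sim\tfrac14\,\varphi(n)\log n\qquad(n\to\infty).$$
Since $\frac15<\frac14$, we obtain b).

Finally, $c(n)>8$ for large $n$. So c) follows from b) and Theorem 2.2. ∎

**3.3. Theorem.** *There is an absolute constant $\ell_0$ with the following property. Let $k$ be a field having a cyclic extension of prime degree $\ell\ge\ell_0$. Then for every $r\ge2$ there are $k$-tori $T_1,\dots,T_r$ of dimension $\ell-1$ such that:*

*a) the product $T_1\times\dots\times T_r$ is rational over $k$;*

*b) no $T_i$ is ruled over $k$;*

*c) every fibration of every $T_i$ has generic fibre of general type, and if this fibre is a curve, its genus exceeds $\ell^{7/6}$.*

*In particular, such tori exist over every finite field, every number field, and every non-archimedean local field.*

**Proof.** Take $n=\ell$. Choose $\ell_0$ so that for all primes $\ell\ge\ell_0$ more than half of the classes are wide and
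$$\tfrac12\,\ell\,\big(c(\ell)/8-1\big)>\ell^{7/6}.$$
This is possible by Theorem 3.2 and because $c(\ell)\sim\ell^{1/5}$. By Theorem 2.2, the torus of any wide class satisfies b) and c).

If a subset of a finite group contains more than half of its elements, then every element of the group is a product of two elements of that subset. So we may choose wide classes $I_1,\dots,I_{r-2}$ arbitrarily, and then find wide classes $I_{r-1},I_r$ such that $I_1\cdots I_r$ is principal. Put $T_i:=T_{I_i}$.

Steinitz's theorem for Dedekind rings gives isomorphisms of $R$-modules $I\oplus J\cong R\oplus IJ$. These are isomorphisms of $G$-lattices, so
$$T_I\times T_J\cong T_R\times T_{IJ}.\tag{3.3}$$
Hence $T_1\times\dots\times T_r\cong(T_R)^r$.

Since $\ell$ is prime, $R$ is isomorphic as a $G$-lattice to the augmentation ideal of $\mathbf Z[G]$. Therefore
$$T_R\cong(\operatorname{Res}_{L/k}\mathbf G_m)/\mathbf G_m .$$
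This is an open subset of the projective space of lines in the $k$-vector space $L$. So $T_R$ is rational, which proves a). ∎

**3.3.1. Corollary.** *Over the same fields there is a non-ruled torus $T$ such that $T\times T$ is ruled and some power of $T$ is rational.*

**Proof.** Take $T=T_I$ with $I$ wide. By (3.3), $T^r$ is birational to $\mathbf P^{(r-1)(\ell-1)}\times T_{I^r}$. Apply this with $r=2$, and with $r$ equal to the order of the class of $I$. ∎

**3.3.2. Corollary.** *Let $B$ be a complex elliptic curve. There are smooth projective complex varieties $X_1,X_2$ with morphisms onto $B$, having rational general fibres, such that neither $X_i$ is ruled, while the component of $X_1\times_BX_2$ dominating $B$ is birational over $B$ to the product of $B$ and a projective space.*

**Proof.** An isogeny of degree $\ell$ onto $B$ gives a cyclic extension of $k=\mathbf C(B)$ of degree $\ell$. Apply Theorem 3.3 with $r=2$, and let $X_i\to B$ be a smooth projective model of $T_i$.

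Suppose that $X_i$ is birational to $Y\times\mathbf P^1$. Every map from $\mathbf P^1$ to $B$ is constant, so the map to $B$ factors through $Y$. Then $T_i$ is ruled over $k$, a contradiction. The assertion about the fibre product is 3.3 a). ∎

## §4. The principal class

**4.1. Voskresenskii's conjecture.** The torus $T_R$ is stably rational for every $n$. Voskresenskii's conjecture predicts that it is rational. Klyachko proved this when $n$ has at most two prime divisors (see [Vo]). Over finite fields the question matters in cryptography [RS].

Theorem 3.2 shows that for large $n$ almost all tori isogenous to $T_R$ are not even ruled. It says nothing about $T_R$ itself, because $\gamma(R)\le1$.

To see this, let $g$ be the generator of $G$, and consider
$$\prod_{p\mid n}(1-g^{n/p})\in\mathbf Z[G].$$
Its coefficients lie in $\{0,\pm1\}$, and it is annihilated by every non-faithful character of $G$. Hence its sequence of coefficients has the form $\operatorname{Tr}(\zeta^j\alpha)$ with $0\ne\alpha\in\mathfrak d^{-1}$. Now take $m=1$ and $v=\alpha$ in (1.1).

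**4.2. Algebraically closed fields.** The isomorphism (3.3) requires both factors to be twisted by the same Galois extension. Over $\mathbf C$ we therefore obtain only the relative statement 3.3.2. Our construction does not decide whether a product of two non-ruled complex varieties can be rational.

## Appendix. Proof of the Technical Lemma

The argument is a coefficient computation of the kind used in Fedder's criterion [Fe]. The passage from such computations to bounds on discrepancies follows Hara and Watanabe [HW].

**A.1. A chart along the divisor.** Shrink the model around a general closed point of $E$. We obtain a smooth affine variety $U$ with étale coordinates $y_1,\dots,y_d$ such that $E=\{y_1=0\}$, the functions $y_2,\dots,y_d$ are invertible, and
$$z_i=y_1^{\langle e_i,v_w\rangle}\varepsilon_i,\qquad F(z)=y_1^{w(F)}\varepsilon,\qquad \Omega=y_1^{A(w)}\varepsilon'\,\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_d}{y_d}.\tag{A.1}$$
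Here $\varepsilon_i,\varepsilon,\varepsilon'$ are invertible on $U$.

In A.2 and A.3 we use only the identities (A.1). We do not use that the $z_i$ generate the function field of $U$. This will matter in A.4.

**A.2. The Cartier operator.** Assume that the characteristic is $p>0$, and let $q=p^j$. The $j$-th iterate $C_q$ of the Cartier operator is an additive operator on rational $d$-forms on $U$, independent of any choice of coordinates (see [BK], §1.3). It has the following description.

Let $\xi_1,\dots,\xi_d$ be any rational functions with
$$\eta_\xi:=\frac{d\xi_1}{\xi_1}\wedge\dots\wedge\frac{d\xi_d}{\xi_d}\ne0 .$$
Then for every rational function $\psi$ and every $m\in\mathbf Z^d$,
$$C_q(\psi^q\xi^m\eta_\xi)=\begin{cases}\psi\,\xi^{m/q}\,\eta_\xi,&m\in q\mathbf Z^d,\\ 0,&\text{otherwise.}\end{cases}\tag{A.2}$$

We claim that every rational $d$-form $\omega$ satisfies
$$\operatorname{ord}_E(C_q\omega)+1\ \ge\ \frac{\operatorname{ord}_E(\omega)+1}{q}.\tag{A.3}$$
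Let $\mathcal O$ be the local ring at the generic point of $E$. Write $\omega=y_1^{\beta}\psi\,\eta_y$ with $\psi\in\mathcal O$ and $\beta=\operatorname{ord}_E(\omega)+1$. Since the $y_i$ are étale coordinates, we can expand
$$\psi=\sum_{0\le m_i<q}\psi_m^q\,y^m,\qquad\psi_m\in\mathcal O .$$
Apply (A.2) with $\xi=y$. Each surviving term is an $\mathcal O$-multiple of $y_1^{(\beta+m_1)/q}\eta_y$, with $m_1\ge0$. This proves (A.3).

**A.3. Positive characteristic.** Put $r:=\lfloor tq\rfloor$ and
$$\omega:=(\chi^{-x}F)^r\,\Omega .$$
The support of $(\chi^{-x}F)^r$ lies in $r(P_F-x)$. This set is contained in $tq(P_F-x)$, because $P_F-x$ is convex and contains the origin. By hypothesis, it therefore contains no nonzero point of $qM$.

Since $x$ is a vertex, the constant term of $(\chi^{-x}F)^r$ is the $r$-th power of the coefficient of $\chi^x$ in $F$. It does not vanish.

By (A.1), $\Omega=\eta_z$ is nonzero, so (A.2) applies with $\xi=z$. It shows that $C_q\omega$ is a nonzero constant multiple of $\Omega$. Now (A.3) reads
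$$A(w)\ \ge\ \frac{A(w)+r\big(w(F)-\langle x,v_w\rangle\big)}{q}.$$
Letting $q\to\infty$, we obtain (2.2).

**A.4. Characteristic zero.** Choose a finitely generated subring $\Lambda\subset\bar k$ over which all the data of A.1 are defined. We require that $y:U_\Lambda\to\mathbf A^d_\Lambda$ is étale, that the identities (A.1) hold, that the invertible functions of A.1 remain invertible, and that the nonzero coefficients of $F$ are units of $\Lambda$.

The subscheme $\{y_1=0\}$ of $U_\Lambda$ is non-empty and of finite type over $\mathbf Z$. So it has a point with values in $\overline{\mathbf F}_p$ for some prime $p$. Make the base change along the resulting homomorphism $\Lambda\to\overline{\mathbf F}_p$. Let $U'$ be the connected component containing this point, and let $E'$ be the component of $\{y_1=0\}$ through it.

The variety $U'$ is smooth, with étale coordinates $y_i$. The identities (A.1) hold on it with the same exponents, and the reduction of $F$ has the same Newton polytope. Inequality (2.2) involves only these exponents, so it follows from A.3 applied to $U'$ and $E'$. ∎
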